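\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\FW}{F\Omega}

\begin{document}
\title[Ball quotients and Frobenius--Witt differentials]{Ball quotients and the stability of Frobenius--Witt differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The obstruction to lifting Frobenius modulo $p^2$ on a smooth $n$-fold defines a vector bundle of rank $n+1$, the bundle of Frobenius--Witt differentials. We determine when this bundle is strongly semistable for a canonically polarized manifold of dimension $n\ge 2$ and large $p$: this happens exactly when the manifold is not a ball quotient. We also show that a rational lifting of Frobenius has poles of degree at least that of $\frac{p-1}{n+1}K_X$, and that among these manifolds only ball quotients can come close to the bound. The proofs use the inverse Cartier transform of Higgs bundles.
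\end{abstract}

\maketitle

A curve of genus $g\ge 2$ in characteristic $p$ never lifts modulo $p^2$ together with its Frobenius. On a Shimura curve at a split prime, however, the Frobenius does lift once the $(p-1)(g-1)$ supersingular points are removed. This phenomenon was studied by Ihara \cite{ihara}. Mochizuki \cite{mochizuki} showed that a general curve has a lifting of the same kind, and he made such liftings the basis of a $p$-adic counterpart of the Fuchsian uniformization; see also \cite{finotti, lsyz}. One can express all of this in terms of a vector bundle. For any smooth $X$ with a lifting modulo $p^2$, the Deligne--Illusie class \cite{di} gives an extension
$$0\to \OO_X\to \FW\to Fr^*\Omega_X^1\to 0$$
whose local splittings are the local liftings of Frobenius. For a curve, the liftings of Ihara and Mochizuki are ones for which $\FW$ is unstable.

Over $\C$ every curve of genus at least two is a quotient of the disk, while in dimension $n\ge 2$ quotients of the ball are rare. So one can ask which varieties of higher dimension share the behaviour above, and whether uniformization by the ball can be read off from the Frobenius modulo $p^2$. Much is known about varieties for which the extension splits \cite{ms, awz}. But as far as we know, its stability for varieties of general type has been understood only for curves and for Shimura varieties. We answer the question for all manifolds $X$ with ample canonical bundle. If $X$ is not a ball quotient, then $\FW$ is strongly stable for almost all $p$ and for every lifting. If $X$ is a ball quotient, then for almost all $p$ it is not even strongly semistable. The poles of Frobenius obey a similar rule. If Frobenius lifts on a dense open set with polar divisor $D$, then
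$$D\cdot K_X^{n-1}\ge \frac{p-1}{n+1}K_X^n.$$
Equality occurs for certain ball quotients in every dimension. For any $X$ which is not a ball quotient, the difference of the two sides is at least a fixed positive multiple of $p$.

The bundle $\FW$ is the inverse Cartier transform, in the sense of Ogus and Vologodsky \cite{ov}, of Simpson's Higgs bundle $\Omega_X^1\oplus \OO_X$. It is thus the first step in a Higgs--de Rham flow. Lan, Sheng and Zuo \cite{lsz2} and Langer \cite{langerI} used boundedness to control these flows when the Chern classes vanish, and Langer also used it to show that the discriminant of a semistable Higgs sheaf cannot be negative. We need the remaining case of positive discriminant. Here we show that the Higgs field disappears after one step, provided that the exterior powers are stable. The argument compares two rates of growth. A nearly destabilizing line subsheaf can be differentiated repeatedly, and this exhibits the transform as a modification, along a divisor of small degree, of an extension of nearly equal line bundles. The discriminant of such a modification is too small, because the transform multiplies discriminants by $p^2$.

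The use of the connection to bound instability is due to Shepherd-Barron \cite{sb}, who also studied the reduction of rank two bundles, without Higgs field, on varieties of dimension at least two; see \cite{langerA} as well. For ball quotients we use a counting argument of Esnault and Groechenig \cite{eg}, which shows that rigid connections are periodic under the flow.

\section{Statement of the main results}

Throughout, $X$ is a smooth connected projective variety of dimension $n\ge 2$ over an algebraically closed field $k$, and $H$ is a very ample divisor. For a torsion free sheaf $V$ of rank $r$, put
$$\deg V=c_1(V)\cdot H^{n-1},\quad \mu(V)=\frac{\deg V}{r},\quad
\Delta(V)=\bigl(c_1(V)^2-2r\ch_2(V)\bigr)\cdot H^{n-2}.$$
The discriminant $\Delta(V)$ is an integer, and it is unchanged when $V$ is tensored with a line bundle.

A Higgs sheaf is a coherent sheaf $G$ with an $\OO_X$-linear map $\theta:G\to \Omega^1_X\otimes G$ satisfying $\theta\wedge\theta=0$. It is nilpotent if it has a finite filtration by Higgs subsheaves such that $\theta$ is zero on the quotients. A Higgs bundle $G$ is stable if $\mu(G')<\mu(G)$ for all Higgs subsheaves with $0<\rank G'<\rank G$. The example to keep in mind is
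$$E_X=\Omega_X^1\oplus\OO_X,\qquad \theta_v(\alpha,f)=(0,\alpha(v))\quad\text{for } v\in T_X.$$
Its discriminant is
$$\Delta(E_X)=\bigl(2(n+1)c_2(X)-nc_1(X)^2\bigr)\cdot H^{n-2}.$$
Suppose that $k=\C$, that $K_X$ is ample and that $H$ is a multiple of $K_X$. By Yau's theorem \cite{yau}, $\Delta(E_X)\ge 0$, with equality if and only if $X$ is a {\em ball quotient}, that is, its universal cover is the unit ball in $\C^n$.

Now let $k$ have characteristic $p>0$, and let $Fr$ denote the absolute Frobenius. A bundle $V$ is strongly (semi)stable if $Fr^{e*}V$ is slope (semi)stable for all $e\ge 0$. A {\em lifting} of $X$ will mean a flat $W_2(k)$-scheme $\tilde X$ with closed fibre $X$. A Frobenius lifting on an open set $U$ is an endomorphism of $\tilde X|_U$ which reduces to $Fr$ and is compatible with the Frobenius of $W_2(k)$. These form a torsor under $Fr^*T_X$. The affine functions on this torsor form a vector bundle $\FW$, which sits in an exact sequence
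\begin{equation}\label{eq:FW}
0\to \OO_X\to \FW\to Fr^*\Omega_X^1\to 0.
\end{equation}
It depends on $\tilde X$. It is the sheaf of total $p$-differentials of \cite{dkrz}, or of Frobenius--Witt differentials of \cite{tsaito}, and the torsor is the reduction of Buium's first jet space \cite{buium}.

A Frobenius lifting $\Phi$ on $U$ is the same as a retraction $\rho_\Phi:\FW|_U\to\OO_U$. When $U$ is dense, we call $\Phi$ a {\em rational Frobenius lifting}. Its {\em polar divisor} is the smallest effective divisor $D$ such that $\rho_\Phi$ extends to a map $\FW\to\OO_X(D)$. In terms of local coordinates $t_i$ on $\tilde X$, if $\Phi^*t_i=t_i^p+pu_i$, then $D$ is defined by the least common denominator of the $u_i$.

Data given over $\C$ have a model $\cX\to S=\Spec R$, where $R\subset\C$ is a finitely generated ring. A {\em reduction} is the fibre $X_s$ over a geometric point $s$ of $S$ of characteristic $p>0$. We say that a statement holds for {\em almost all reductions} if it holds for all such $s$ in some dense open subset of $S$. By Chevalley's theorem this does not depend on the model. We are free to assume that $p$ exceeds any given bound. Almost all reductions have liftings, since $S$ is generically smooth over $\Z$. But the liftings considered below need not come from the model.

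Given a lifting, let $C^{-1}$ be the inverse Cartier transform, which is recalled in the next section. Here is the general result.

\begin{thm}\label{thm:higgs}
Let $k=\C$, and let $E$ be a nilpotent Higgs bundle of rank $r$ on $X$. Suppose that $\Delta(E)\ne 0$, and that the Higgs bundles $\wedge^jE$ are stable for $0<j<r$. Then there is an $\epsilon>0$ with the following property. For almost all reductions, for every lifting and every $e\ge 0$, each subsheaf $A$ of $V=Fr^{e*}C^{-1}(E_s)$ with $0<\rank A<r$ satisfies
$$\mu(A)\le \mu(V)-\epsilon p^{e+1}.$$
In particular, the vector bundle underlying $C^{-1}(E_s)$ is strongly stable.
\end{thm}

The subsheaf $A$ is not assumed to be preserved by any connection. Our main result is the following dichotomy.

\begin{thm}\label{thm:ball}
Let $X$ be a complex projective manifold of dimension $n\ge 2$ with $K_X$ ample, and measure slopes with respect to $K_X$.
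\begin{enumerate}
\item[(a)] If $X$ is not a ball quotient, then $\FW$ is strongly stable for almost all reductions and every lifting.
\item[(b)] If $X$ is a ball quotient, then there is an integer $e$ such that $Fr^{e*}\FW$ is not semistable for almost all reductions and every lifting.
\end{enumerate}
\end{thm}

This can be stated entirely in positive characteristic.

\begin{cor}\label{cor:charp}
Fix an integer $N$ and a polynomial $P$ of degree $n\ge 2$. There is a constant $p_0$ such that the following holds in characteristic $p>p_0$. Let $X\subset \PP^N_k$ be a smooth connected variety with Hilbert polynomial $P$ and with $K_X$ ample, and choose any lifting. Then $\FW$ is strongly semistable with respect to $K_X$ if and only if
$$\bigl(2(n+1)c_2(X)-nc_1(X)^2\bigr)\cdot K_X^{n-2}>0,$$
and in this case it is strongly stable.
\end{cor}

The last theorem needs no positivity assumption on $K_X$. Its first part is elementary, and for curves it is classical.

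\begin{thm}\label{thm:poles}
\-
\begin{enumerate}
\item[(a)] Let $k$ have characteristic $p>0$, and let $D$ be the polar divisor of a rational Frobenius lifting on a lifting of $X$. Then $(n+1)D-(p-1)K_X$ is linearly equivalent to an effective divisor.
\item[(b)] Let $k=\C$, and suppose that $\Delta(E_X)\ne 0$. Then there is an $\epsilon>0$ such that
$$\deg\bigl((n+1)D-(p-1)K_{X_s}\bigr)\ge \epsilon p$$
for almost all reductions, every lifting, and the polar divisor $D$ of every rational Frobenius lifting.
\end{enumerate}
\end{thm}

Together with Yau's theorem, this gives:

\begin{cor}
If $K_X$ is ample and $X$ is not a ball quotient, then there is an $\epsilon>0$ such that, for almost all reductions and every lifting, every rational Frobenius lifting satisfies
$$D\cdot K_X^{n-1}\ge \Bigl(\frac{1}{n+1}+\epsilon\Bigr)\,p\,K_X^n.$$
\end{cor}

We will see in the last section that ball quotients have to be excluded.

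\section{Proof of theorem \ref{thm:higgs}}

We start with an estimate which is valid in any characteristic. Fix an integer $a\ge 1$ such that $T_X(aH)$ is globally generated, and put $b=n(a+1)$. Taking the determinant shows that $naH-K_X$ is nef. For a class $\gamma$ of codimension two, we write $\langle\gamma\rangle=\gamma\cdot H^{n-2}$.

\begin{lemma}\label{lemma:int}
If $A$ and $B$ are effective divisors, then
$$\langle A^2\rangle\le (\deg A)^2,\qquad \langle A\cdot B\rangle\ge -b\,\deg A\,\deg B.$$
\end{lemma}

\begin{proof}
We may restrict to a smooth surface $Y$ cut out by $n-2$ general members of $|H|$. The first inequality then follows from the Hodge index theorem. By bilinearity, it suffices to check the second for integral curves on $Y$, and it is clear for distinct ones. For an integral curve $C$, adjunction gives
$$C^2\ge -2-K_Y\cdot C\ge -2-(na+n-2)\deg C\ge -b(\deg C)^2.\qedhere$$
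\end{proof}

Let $m$ be a positive integer. We will call a vector bundle $V$ {\em $m$-bounded} if $mH-c_1(V)$ is nef, and $V$ has a finite filtration by coherent subsheaves such that $Q(mH)$ is globally generated for each successive quotient $Q$.

\begin{prop}\label{prop:disc}
Let $V$ be an $m$-bounded vector bundle of rank $r$, and let $N$ be a line bundle. Suppose that there is a filtration $0=V_0\subset V_1\subset\dots\subset V_r=V$ such that each $V_i/V_{i-1}$ is torsion free of rank one and receives a nonzero map from $N$. Put $\delta=\deg V-r\deg N$ and $c=4^{r+1}r^2b$. Then $\delta\ge 0$ and
$$|\Delta(V)|\le c\,\delta\,(m+\delta).$$
\end{prop}

\begin{proof}
There are effective divisors $D_i$ and subschemes $Z_i$ of codimension at least two such that
$$N\subseteq V_i/V_{i-1}=N(D_i)\otimes I_{Z_i}\subseteq N(D_i).$$
Let $D=\sum D_i$. Then $c_1(V)=rc_1(N)+D$ and $\deg D=\delta$. We have
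\begin{equation}\label{eq:Delta}
\Delta(V)=\langle D^2\rangle-2r\langle\ch_2(V\otimes N^{-1})\rangle .
\end{equation}
By lemma \ref{lemma:int},
$\langle\ch_2(V\otimes N^{-1})\rangle\le\frac12\sum\langle D_i^2\rangle\le \frac12\delta^2$,
and hence $\Delta(V)\ge -(b+r)\delta^2$. It remains to bound $\Delta(V)$ from above, which amounts to bounding the $Z_i$.

Define effective divisors by $P_0=0$ and $P_i=2P_{i-1}+D_i$. We construct subsheaves $0=B_0\subset B_1\subset\dots\subset B_r$ with $B_i\subseteq V_i$, such that
$$B_i/B_{i-1}\cong N(-P_{i-1})$$
and such that $T_i=V_i/B_i$ is annihilated by the ideal $\OO_X(-P_i)$. Suppose that $B_{i-1}$ has been found. Let $N'\subseteq V_i/B_{i-1}$ be the preimage of $N\subseteq V_i/V_{i-1}$. It is an extension of $N$ by $T_{i-1}$. The multiplication map $N'\otimes\OO_X(-P_{i-1})\to N'$ is zero on $T_{i-1}\otimes\OO_X(-P_{i-1})$. It therefore induces a map $N(-P_{i-1})\to N'$ which lifts the inclusion $N(-P_{i-1})\subseteq N$. Let $B_i\subseteq V_i$ be the preimage of its image. Then $B_i\cap V_{i-1}=B_{i-1}$, so there is an exact sequence
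$$0\to T_{i-1}\to T_i\to N(D_i)/N(-P_{i-1}).$$
This shows that $T_i$ is annihilated by $\OO_X(-2P_{i-1}-D_i)$, as required.

Put $T=T_r$, $P=P_r$ and $d=2^r\delta$. All the $P_i$ have degree at most $d$, and
$$c_1(T)=D+P_0+\dots+P_{r-1}=P.$$
The torsion sheaf $T$ is a quotient of $V$. So $T(mH)$ has a filtration with globally generated quotients, and we can refine this to a filtration whose quotients are structure sheaves $\OO_{Y_j}$ of proper closed subschemes. Let $A_j$ be the divisorial part of $Y_j$. Then $I_{Y_j}$ is the product of $\OO_X(-A_j)$ with an ideal of codimension at least two, so that
$$\langle\ch_2(\OO_{Y_j})\rangle\ge-\tfrac12\langle A_j^2\rangle\ge -\tfrac12(\deg A_j)^2.$$
Since $\sum\deg A_j=\deg P\le d$ and $\ch_2(T(mH))=\ch_2(T)+mH\cdot P$, we obtain
$$\langle\ch_2(T)\rangle\ge -md-\tfrac12d^2.$$
We now compute \eqref{eq:Delta} from the sequence $0\to B_r\to V\to T\to 0$, and substitute $rc_1(N)=c_1(V)-D$. The result is
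$$\Delta(V)=\langle D^2\rangle-r\sum_{i<r}\langle P_i^2\rangle-2r\langle\ch_2(T)\rangle+2\langle c_1(V)\cdot P\rangle-2\langle D\cdot P\rangle.$$
Since $mH-c_1(V)$ is nef, $\langle c_1(V)\cdot P\rangle\le md$. Lemma \ref{lemma:int} now gives
$$\Delta(V)\le \delta^2+r^2bd^2+2rmd+rd^2+2md+2b\delta d\le c\,\delta(m+\delta).\qedhere$$
\end{proof}

Next assume that $k$ has characteristic $p>2$, and fix a lifting of $X$. A flat sheaf is a coherent sheaf with an integrable connection. For any coherent $G$, the sheaf $Fr^*G$ has a canonical connection, and by Cartier descent \cite[thm 5.1]{katz} its horizontal subsheaves are exactly the sheaves $Fr^*G'$ with $G'\subseteq G$. Say that a Higgs field, or a $p$-curvature, has exponent at most $\ell$ if the product of its values on any $\ell$ local vector fields is zero. A nilpotent Higgs bundle has exponent at most its rank. Choose Frobenius liftings on the members of an open cover $\{U_\alpha\}$, and let $h_{\alpha\beta}\in\Gamma(U_\alpha\cap U_\beta,Fr^*T_X)$ be their differences.

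\begin{thm}[Ogus--Vologodsky]\label{thm:ov}
There is an exact equivalence $C^{-1}$ from Higgs sheaves of exponent at most $p-1$ to flat sheaves whose $p$-curvature has exponent at most $p-1$, with the following properties.
\begin{enumerate}
\item The sheaf $C^{-1}(G)$ is obtained by gluing the sheaves $Fr^*G|_{U_\alpha}$ by the truncated exponentials $\exp(h_{\alpha\beta}(Fr^*\theta))$. If $\theta=0$, then $C^{-1}(G)$ is $Fr^*G$ with its canonical connection.
\item For nilpotent Higgs bundles of rank at most $r$, where $r^2<p$, the functor commutes with duals, with tensor products of two bundles, and with exterior powers.
\item If $G$ is a nilpotent Higgs bundle and $n+\rank G<p$, then
$$\dim H^i_{dR}(X,C^{-1}(G))=\dim H^i_{Dol}(X,G),$$
where the right side denotes the hypercohomology of $(\Omega_X^\bullet\otimes G,\theta)$.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[thm 2.8, cor 2.27]{ov}. We use the explicit form of the functor, for the absolute Frobenius, given in \cite[\S 2]{lsz1}. It makes (1) and (2) evident.
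\end{proof}

It follows that the horizontal subsheaves of $C^{-1}(G)$ are the sheaves $C^{-1}(G')$, where $G'\subseteq G$ is a Higgs subsheaf. By filtering $G$, we also see that
\begin{equation}\label{eq:ch}
\ch_i\bigl(Fr^{e*}C^{-1}(G)\bigr)=p^{(e+1)i}\ch_i(G).
\end{equation}
Let us call a Higgs bundle $G$ $m$-bounded if the filtration in the earlier definition can be chosen to consist of Higgs subsheaves, with $\theta=0$ on the quotients. In this case $Fr^{e*}C^{-1}(G)$ is filtered by the pullbacks of these quotients under $Fr^{e+1}$. It is therefore $p^{e+1}m$-bounded.

The next lemma supplies the filtration needed in proposition \ref{prop:disc}. What matters is that the twist has order $p^e$, while slopes have order $p^{e+1}$.

\begin{lemma}\label{lemma:flag}
Let $G$ be a nilpotent Higgs bundle of rank $r<p$, and let $M$ be a saturated invertible subsheaf of $V=Fr^{e*}C^{-1}(G)$. Put $N=M(-rap^eH)$. Then there is a saturated Higgs subsheaf $G'\subseteq G$ and a filtration
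$$0=V_0\subset V_1=M\subset V_2\subset\dots\subset V_t=Fr^{e*}C^{-1}(G')$$
such that each $V_i/V_{i-1}$ is torsion free of rank one and receives a nonzero map from $N$.
\end{lemma}

\begin{proof}
Write $V^{(j)}=Fr^{j*}C^{-1}(G)$. We give $V^{(0)}$ its connection as an inverse Cartier transform, and $V^{(j)}$ the canonical connection for $j>0$. Suppose that we have saturated subsheaves $M=V_1\subset\dots\subset V_i$ of $V$, with $\rank V_l=l$, and nonzero maps
$$M(-(l-1)ap^eH)\to V_l/V_{l-1},\qquad 1\le l\le i.$$
Let $j\ge 0$ be the smallest integer such that $V_i=Fr^{(e-j)*}W$ for a subsheaf $W\subseteq V^{(j)}$. Since $Fr$ is faithfully flat, $W$ is saturated. If $W$ is horizontal, then $j=0$ by Cartier descent. In that case $W=C^{-1}(G')$ for a saturated Higgs subsheaf $G'$, and we are done. This happens at the latest when $i=r$.

Otherwise the connection induces a nonzero $\OO_X$-linear map $T_X\otimes W\to V^{(j)}/W$. Since $T_X(aH)$ is globally generated, we get a nonzero map $W(-aH)\to V^{(j)}/W$. Pull it back by $Fr^{e-j}$ and multiply by a nonzero section of a multiple of $H$. Since $V/V_i$ is torsion free, this gives a nonzero map
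$$V_i(-ap^eH)\to V/V_i.$$
Let $l$ be the smallest index such that this map is nonzero on $V_l(-ap^eH)$. Then it induces an injection
$$(V_l/V_{l-1})(-ap^eH)\to V/V_i.$$
Define $V_{i+1}/V_i$ to be the saturation of the image. It receives a nonzero map from $M(-lap^eH)$, and hence from $M(-iap^eH)$. This completes the inductive step.
\end{proof}

\begin{prop}\label{prop:line}
Let $G$ be a stable $m$-bounded Higgs bundle of rank $r$ with $\Delta(G)\ne 0$. With $c$ as in proposition \ref{prop:disc}, put
$$\epsilon=\frac{1}{4rc(m+1)},$$
and suppose that $p\ge raH^n/\epsilon$. Then for all $e\ge0$, every invertible subsheaf $M$ of $V=Fr^{e*}C^{-1}(G)$ satisfies
$$\deg M\le\mu(V)-\epsilon p^{e+1}.$$
\end{prop}

\begin{proof}
Put $q=p^{e+1}$, so that $\mu(V)=q\mu(G)$. Suppose that $\deg M>q(\mu(G)-\epsilon)$. The saturation of $M$ is reflexive of rank one, and hence invertible, so we may assume that $M$ is saturated. Take $N$ and $G'$ as in lemma \ref{lemma:flag}. The filtration given there shows that
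$$q\mu(G')\ge\deg N=\deg M-\frac{raH^n}{p}\,q>q(\mu(G)-2\epsilon).$$
If $G'$ had rank less than $r$, then stability would give $\mu(G')\le\mu(G)-1/r^2$. Since $2\epsilon\le 1/r^2$, we must have $G'=G$.

So proposition \ref{prop:disc} applies to the $qm$-bounded bundle $V$, with $\delta<2r\epsilon q\le q$. Since $\Delta(G)$ is a nonzero integer, \eqref{eq:ch} gives
$$q^2\le|\Delta(V)|\le c\cdot 2r\epsilon q\cdot(m+1)q=\tfrac12q^2,$$
which is absurd.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of theorem \ref{thm:higgs}]
Put $G_j=\wedge^jE$ for $0<j<r$. The splitting principle gives
$$\Delta(G_j)=\frac1r\binom{r}{j}\binom{r-2}{j-1}\Delta(E)\ne0.$$
Choose $a$ as above. For each $j$, choose a filtration of $G_j$ by Higgs subsheaves with $\theta=0$ on the quotients. Choose $m$ so that these quotients become globally generated after twisting by $mH$, and so that each $mH-c_1(G_j)$ is ample. Spread everything out over $S$. After shrinking $S$, the quotients are flat over $S$, the same $a$ works on every fibre, and every $G_{j,s}$ is $m$-bounded. The numbers $H^n$ and $\Delta(G_{j,s})$ do not depend on $s$.

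We can also assume that every $G_{j,s}$ is stable, by the usual argument for openness of stability (cf. \cite[prop 2.3.1]{hl}). Namely, by Grothendieck's lemma, the destabilizing torsion free quotients have only finitely many Hilbert polynomials. The Higgs quotients with these polynomials form a closed subscheme of a projective Quot scheme over $S$, and its image misses the generic point.

Finally, we may assume that $p>r^2$, and that $p$ is large enough for proposition \ref{prop:line} to apply to each $G_{j,s}$, with a constant $\epsilon_j$. None of these choices involves the lifting. Let $A\subset V=Fr^{e*}C^{-1}(E_s)$ have rank $j$. Then $\det A$ is an invertible subsheaf of $\wedge^jV=Fr^{e*}C^{-1}(G_{j,s})$. Therefore
$$j\mu(A)\le j\mu(V)-\epsilon_jp^{e+1},$$
and we can take $\epsilon=\min_j\epsilon_j/j$.
\end{proof}

\section{Proof of theorem \ref{thm:ball}}

For $E_X$, the gluing maps in theorem \ref{thm:ov} are $(\alpha,f)\mapsto(\alpha,f+h_{\alpha\beta}(\alpha))$. Up to a sign, which does not affect the bundle, these are the transition maps of \eqref{eq:FW}. Thus
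\begin{equation}\label{eq:CE}
C^{-1}(E_X)\cong\FW,
\end{equation}
and the transform of the Higgs subbundle $\OO_X\subset E_X$ is the subbundle $\OO_X\subset\FW$.

For the rest of this section, $k=\C$ and $H$ is a very ample multiple of $K_X$.

\begin{lemma}\label{lemma:wedge}
The Higgs bundles $\wedge^jE_X$ are stable for $1\le j\le n$.
\end{lemma}

\begin{proof}
By Aubin and Yau \cite{aubin, yau}, $X$ has a K\"ahler--Einstein metric. So each $\Omega_X^i$ is Hermite--Einstein, and hence semistable \cite[chap V]{kobayashi}. Its slope is $i\mu_0$, where $\mu_0=\mu(\Omega_X^1)>0$.

We have $\wedge^jE_X=\Omega_X^j\oplus\Omega_X^{j-1}$. Up to sign, $\theta_v$ is contraction with $v$ from the first summand to the second. Let $G'$ be a Higgs subsheaf of nonzero rank less than that of $\wedge^jE_X$. Let $A$ be its image in $\Omega_X^j$, let $B=G'\cap\Omega_X^{j-1}$, and let $x$ and $y$ be the ranks of $A$ and $B$. Then
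$$\mu(G')\le\Bigl(j-1+\frac{x}{x+y}\Bigr)\mu_0,\qquad
\mu(\wedge^jE_X)=\Bigl(j-1+\frac{n-j+1}{n+1}\Bigr)\mu_0.$$
So we have to show that $jx<(n-j+1)y$.

Choose a basis $e_1,\dots,e_n$ of $\Omega_X^1$ at the generic point, and order the monomials $e_I$ by the value of $\sum_{i\in I}2^i$. Let $\mathcal A$ and $\mathcal B$ be the collections of index sets of the leading monomials of nonzero elements of $A$ and $B$ at this point. They have $x$ and $y$ elements. All contractions of $A$ lie in $B$. If $\alpha$ has leading monomial $e_I$ and $i\in I$, then its contraction with the $i$th dual basis vector has leading monomial $e_{I-\{i\}}$. Hence $\mathcal B$ contains each $(j-1)$-element subset of each member of $\mathcal A$.

Counting the pairs $J\subset I$ with $J\in\mathcal B$ and $I\in\mathcal A$ gives $jx\le(n-j+1)y$. If equality holds, then every $j$-element set containing a member of $\mathcal B$ belongs to $\mathcal A$. The inclusion graph on the subsets of size $j-1$ and $j$ is connected. So in that case $\mathcal A$ and $\mathcal B$ are both empty or both everything, contrary to the assumption on the rank.
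\end{proof}

If $X$ is not a ball quotient, then $\Delta(E_X)>0$ by Yau's theorem. So part (a) of theorem \ref{thm:ball} follows from theorem \ref{thm:higgs}, lemma \ref{lemma:wedge} and \eqref{eq:CE}.

For part (b), we need some facts about rigid flat bundles. Put $r=n+1$. Let $\cR$ be the set of isomorphism classes of irreducible flat bundles $V$ of rank $r$ on $X$ with trivial determinant and with
$$H^1_{dR}(X,\End_0V)=0,$$
where $\End_0$ denotes the trace free endomorphisms. These are isolated points of the character variety, so $\cR$ is finite. By Simpson \cite[lemma 4.5]{simpson}, each $V\in\cR$ underlies a complex variation of Hodge structure, and the associated graded $\Gr V$ of its Hodge filtration is the Higgs bundle which corresponds to $V$ in nonabelian Hodge theory. Consequently the $\Gr V$ are stable, nilpotent and pairwise nonisomorphic. They have trivial determinant and vanishing rational Chern classes. Furthermore $H^1_{Dol}(X,\End_0\Gr V)=0$ by \cite[lemma 2.2]{simpson}.

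We spread out all $V\in\cR$, with their filtrations. After shrinking $S$, the Higgs bundles $\Gr V_s$ are stable and pairwise nonisomorphic, and their groups $H^1_{Dol}(\End_0)$ vanish. Then $V_s$ is stable as a flat bundle, which means that its horizontal subsheaves of intermediate rank have negative degree. The next lemma, with its proof, is a special case of the periodicity argument in \cite[\S 4]{eg}.

\begin{lemma}\label{lemma:perm}
For almost all reductions and every lifting, there is a permutation $\sigma$ of $\cR$ such that $C^{-1}(\Gr V_s)\cong(\sigma V)_s$ for all $V\in\cR$.
\end{lemma}

\begin{proof}
Consider flat bundles $U$ on the geometric fibres of $\cX\to S$ with the following properties: $U$ is stable as a flat bundle, it has the Hilbert polynomial of $\OO^{r}$, its determinant is trivial, and $H^1_{dR}(\End_0U)=0$. We claim that after shrinking $S$, every such $U$ is the restriction of a member of $\cR$.

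Gieseker semistable flat sheaves with a fixed Hilbert polynomial on the fibres of $\cX\to S$ form a bounded family. This is Langer's boundedness theorem \cite{langerA}, in the form underlying the moduli spaces of \cite[thm 1.1]{langerD}. So all of our bundles occur in one family $\{U_z\}$ over an $S$-scheme $Z$ of finite type. The listed properties define a constructible subset $Z^0\subseteq Z$. For each $V\in\cR$, let $Z_V$ be the set of $z\in Z^0$ for which there is a nonzero horizontal map $V_z\to U_z$. It is constructible by semicontinuity. Such a map is an isomorphism, since both flat bundles are stable of the same rank and degree. By the definition of $\cR$, the constructible set $Z^0-\bigcup_VZ_V$ has no points over the generic point of $S$. Removing the closure of its image from $S$ proves the claim.

Now let $V\in\cR$ and $U=C^{-1}(\Gr V_s)$, with $p$ large. By theorem \ref{thm:ov} and \eqref{eq:ch}, $U$ has all four properties. So $U\cong(\sigma V)_s$ for some $\sigma V\in\cR$. If $\sigma V=\sigma V'$, then $\Gr V_s\cong\Gr V'_s$ because $C^{-1}$ is an equivalence, and so $V=V'$. Thus $\sigma$ is injective, and hence bijective.
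\end{proof}

\begin{lemma}\label{lemma:trivial}
Let $V\in\cR$. If the vector bundle underlying $V_s$ is semistable, then the Hodge filtration of $V$ has only one step, so that $\Gr V=(V,0)$.
\end{lemma}

\begin{proof}
Otherwise the lowest nonzero graded piece is a proper Higgs subbundle of $\Gr V$, and so it has negative degree. But it is also a quotient bundle of $V$, which has degree zero. The same is then true on $X_s$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:ball}(b)]
We may replace $X$ by a connected finite \'etale cover. Indeed, a lifting of $X_s$ induces one of the cover, the formation of $\FW$ commutes with \'etale pullback, and a semistable bundle stays semistable on the cover by Galois descent of the Harder--Narasimhan filtration. By Selberg's lemma, we can therefore assume that $X$ is the quotient of the ball by a torsion free cocompact lattice $\Gamma\subset SU(n,1)$.

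The dual of the standard representation of $\Gamma$ defines an irreducible flat bundle $V_0$ with trivial determinant. It is the uniformizing variation of Hodge structure, and
$$\Gr V_0\cong E_X\otimes L$$
for a line bundle $L$ with $L^{n+1}\cong\OO_X(-K_X)$, cf. \cite[\S 9]{simpson0}. Since $n\ge 2$, Weil's rigidity theorem \cite{weil} gives $H^1(\Gamma,\mathfrak{su}(n,1))=0$. Thus $V_0\in\cR$.

Choose a reduction and a lifting for which lemma \ref{lemma:perm} holds, and put $V_i=\sigma^iV_0$. Then $V_f=V_0$ for some $1\le f\le|\cR|$. By \eqref{eq:CE},
$$V_{1,s}\cong\FW\otimes L_s^p.$$
Put $e=|\cR|$, and suppose that $Fr^{e*}\FW$ is semistable. Then so is $Fr^{i*}V_{1,s}$ for each $i\le e$. Lemma \ref{lemma:trivial} gives $\Gr V_1=(V_1,0)$, and therefore $V_{2,s}\cong Fr^*V_{1,s}$. Continuing in this way, we find that
$$V_{i,s}\cong Fr^{(i-1)*}V_{1,s},\qquad \Gr V_i=(V_i,0)$$
for $1\le i\le f$. For $i=f$, this says that the Higgs field of $E_X\otimes L$ is zero, which is false.
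\end{proof}

\begin{proof}[Proof of corollary \ref{cor:charp}]
The varieties in question are parametrized by an open subscheme $\mathcal H$ of the Hilbert scheme of $\PP^N_\Z$, which is of finite type over $\Z$. Let $S\subseteq\mathcal H$ be an integral closed subscheme. If $S$ does not dominate $\Spec\Z$, then it lies over a single prime. If it does, embed its function field into $\C$. Theorem \ref{thm:ball} and Yau's theorem show that the assertion holds over a dense open subset of $S$. The corollary follows by noetherian induction.
\end{proof}

\section{Proof of theorem \ref{thm:poles}}

Let $\Phi$ be a rational Frobenius lifting with polar divisor $D$. Dividing its differential by $p$ gives a rational map $\zeta:Fr^*\Omega_X^1\to\Omega_X^1$. In local coordinates with $\Phi^*t_i=t_i^p+pu_i$, we have
$$\zeta(dt_i)=t_i^{p-1}dt_i+du_i.$$
The determinant of $\zeta$ is a rational section of $\OO_X((1-p)K_X)$. As in \cite{ms}, it is not zero, because the Cartier operator sends $\zeta(dt_1)\wedge\dots\wedge\zeta(dt_n)$ to $dt_1\wedge\dots\wedge dt_n$. Write $u_i=v_i/g$, where $g$ is a local equation for $D$ and the $v_i$ are regular. Then
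$$\zeta(dt_i)=\frac{\alpha_i}{g}-\frac{v_i\,dg}{g^2}$$
with $\alpha_i$ regular. In the exterior product of these forms, $dg$ can occur at most once in each term. So $g^{n+1}\det\zeta$ is regular, and $\det\zeta$ is a nonzero section of $\OO_X((n+1)D-(p-1)K_X)$. This proves (a).

For (b), put $r=n+1$, and consider the dual Higgs bundle
$$G=E_X^\vee=T_X\oplus\OO_X,\qquad\theta_v(w,f)=(-fv,0).$$
It has $\Delta(G)=\Delta(E_X)\ne0$. As in the proof of theorem \ref{thm:higgs}, we can choose $a$ and $m$ so that, for almost all reductions, $T_{X_s}(aH)$ is globally generated and $G_s$ is $m$-bounded. We make no assumption about stability. Fix such a reduction with $p>r^2$, a lifting, and a rational Frobenius lifting $\Phi$, and drop $s$ from the notation.

By \eqref{eq:CE}, $V=C^{-1}(G)$ is the dual of $\FW$, and $C^{-1}(T_X)\subset V$ is the annihilator of $\OO_X\subset\FW$. The map $\rho_\Phi:\FW\to\OO_X(D)$ is surjective outside a set of codimension two. So its dual identifies $M=\OO_X(-D)$ with a saturated subsheaf of $V$. Since $\rho_\Phi(1)=1$, $M$ is not contained in $C^{-1}(T_X)$.

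Apply lemma \ref{lemma:flag} with $e=0$. The resulting Higgs subsheaf $G'$ is not contained in $T_X$. So at the generic point it contains an element $(w,f)$ with $f\ne0$, and then the formula for $\theta$ shows that it contains all of $T_X$ there. Hence $G'=G$. Proposition \ref{prop:disc} now gives
$$p^2\le|\Delta(V)|\le c\,\delta\,(pm+\delta),$$
where
$$\delta=r\deg D-p\deg K_X+r^2aH^n.$$
This forces $\delta\ge p/(c(m+1))$. The degree of $(n+1)D-(p-1)K_X$ differs from $\delta$ by the constant $\deg K_X-r^2aH^n$. So (b) holds for large $p$ with $\epsilon=1/(2c(m+1))$.\qed

\section{Liftings with the fewest poles}

We finish by showing that theorem \ref{thm:poles}(a) is sharp. Equality holds when the flow returns to the uniformizing Higgs bundle after a single step. In the notation of lemma \ref{lemma:perm}, this is the case $\sigma V_0=V_0$.

\begin{prop}
Let $k$ have characteristic $p>2$, and fix a lifting of $X$. Let $L$ be a line bundle. Suppose that the flat bundle $V=C^{-1}(E_X\otimes L)$ has a subbundle $F^1$ of rank $n$, such that the graded Higgs bundle $F^1\oplus V/F^1$ is isomorphic to $E_X\otimes L=(\Omega_X^1\otimes L)\oplus L$. Then there is a rational Frobenius lifting whose polar divisor satisfies
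$$(n+1)D\sim(p-1)K_X.$$
\end{prop}

\begin{proof}
We have $V=\FW\otimes L^p$. So the projection $V\to V/F^1\cong L$ gives a surjection $\rho:\FW\to L^{1-p}$. The Higgs field is injective on $F^1$, and therefore $F^1$ does not contain the horizontal subbundle $L^p\subset V$. Thus $\rho(1)\ne0$. Let $D$ be the divisor of this section. Then $\rho/\rho(1)$ is a retraction on $X-D$ with polar divisor $D$. Comparing the determinants of $V$ and of its associated graded shows that $\OO_X(K_X)\otimes L^{n+1}$ is isomorphic to its $p$th power. Since $\OO_X(D)\cong L^{1-p}$, the formula follows.
\end{proof}

Examples in every dimension are given by the compact unitary Shimura varieties of Harris and Taylor \cite[chap III]{ht}, at completely split primes of good reduction. They are ball quotients. They carry a one dimensional $p$-divisible group of height $n+1$ whose Kodaira--Spencer map is an isomorphism. The Dieudonn\'e module of this group, or of its dual, is therefore a filtered flat bundle with associated graded of the form $E_X\otimes L$. Its Frobenius identifies it modulo $p$ with $C^{-1}(E_X\otimes L)$, by \cite[prop 4.1]{lsz1}. So the proposition applies, and $D$ is the divisor of the Hasse invariant.

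\end{document}
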